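\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\gsum}{\sideset{}{^G}\sum}

\begin{document}

\title{Orders on buildings and a spectral obstruction to left-orderability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group satisfying the local spectral criterion for property~(T) has no nontrivial left-orderable quotient, and that all of its actions on the circle by homeomorphisms have finite image. The same holds for every cocompact lattice on a thick irreducible affine building of dimension at least two, exotic buildings included.

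By the same method, a cocompact lattice in a product of trees has a nontrivial left-orderable quotient only if it maps onto $\ZZ$. In particular, no Burger--Mozes simple group is left-orderable.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 2014, W. Dicks and Z. \v{S}uni\'c~\cite{DS} showed how to assemble orders on the links of a tree into an invariant order on its vertices. For trivial edge stabilizers, this recovers the left-orderability of free products of left-orderable groups. For other edge stabilizers there is a criterion due to V.~V. Bludov and A.~M.~W. Glass~\cite{BG} and to I.~M. Chiswell~\cite{Ch}, but it is hard to test even for an amalgam of two free groups over a subgroup of finite index. Among such amalgams are the simple groups of M.~Burger and S.~Mozes~\cite{BM}, which are lattices in products of two trees. One is thus led to ask which groups acting on complexes of higher dimension can be ordered, and whether the links decide the matter.

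For lattices in Lie groups much is known. In 1994, D.~Witte Morris~\cite{Wi} proved that arithmetic groups of higher $\QQ$-rank are not left-orderable. In 1999, \'E.~Ghys~\cite{Gh}, and M.~Burger and N.~Monod~\cite{BMo}, found finite orbits for actions of higher-rank lattices on the circle; see~\cite{WZ} and~\cite{BFS} for other local fields and for products. In 2020, B.~Deroin and S.~Hurtado~\cite{DH} proved that irreducible lattices in real semisimple groups of higher rank and finite centre are not left-orderable. Their proof rests on the dynamics of the ambient Lie group.

For actions on Hilbert spaces no ambient group is needed. In 1973, H.~Garland~\cite{Ga} deduced vanishing theorems from spectral gaps in links. Between 1996 and 1998, A.~\.Zuk~\cite{Zu96}, W.~Ballmann and J.~\'Swi\c{a}tkowski~\cite{BS}, and P.~Pansu~\cite{Pa} obtained property~(T) in this way. In 2002, A.~Navas~\cite{Na02} proved that groups of $C^{1+\alpha}$ circle diffeomorphisms with property~(T) are finite when $\alpha>1/2$. He later asked what happens for homeomorphisms of the circle and of the interval~\cite[Questions 2 and 3]{Na18}.

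We show here that Garland's method applies directly to homeomorphisms. Call a group $G$ \emph{$1$-rigid} if every homomorphism $G\to\Homeo_+(\RR)$ is trivial and every homomorphism $G\to\Homeo(S^1)$ has finite image. For countable $G$, the first condition says that $G$ has no nontrivial left-orderable quotient~\cite[Section 1.1]{DNR}. Call an action on a locally finite complex \emph{geometric} if it has finite vertex stabilizers and finitely many orbits of vertices. We prove three statements.
\begin{quote}
(*) A group acting geometrically on a connected simplicial $2$-complex whose links are connected and have spectral gap greater than $1/2$ is $1$-rigid.

\smallskip\noindent
($\dag$) A group acting geometrically on a thick irreducible affine building of dimension at least $2$ is $1$-rigid.

\smallskip\noindent
($\ddag$) A group acting geometrically on a product of trees and such buildings, preserving the factors, has a nontrivial left-orderable quotient if and only if it maps onto $\ZZ$.
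\end{quote}
The constant in~(*) is the one in the criterion for property~(T), and it is sharp.

In Section~\ref{sec:chains}, we replace an action on the line by an invariant, totally ordered family of harmonic functions. This adapts the work of B.~Deroin, V.~Kleptsyn, A.~Navas and K.~Parwani~\cite{DKNP} to graphs with several orbits of vertices. The function $\Phi$ used there is theirs.

In Section~\ref{sec:variance}, we attach a Euclidean seminorm to each vertex. Garland's argument needs these seminorms to agree, and they do not. The new ingredient is an inequality that replaces their agreement. It comes from counting rises and falls: the difference of the distribution functions of two non-atomic probability measures on the circle rises through each level as often as it falls through it, and so it has the same law under both measures.

In Section~\ref{sec:buildings}, we deduce~(*) and~($\dag$). In Section~\ref{sec:products}, we prove a splitting theorem for arbitrary products of graphs, and deduce~($\ddag$). Section~\ref{sec:examples} contains examples.

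\begin{remark}
Harmonic families of measures on the circle were used by W.~Thurston~\cite{Th} to study flat circle bundles. The local estimate in the proof of~($\dag$) uses angles between subspaces, as in work on property~(T) by J.~Dymara and T.~Januszkiewicz~\cite{DJ}, M.~Kassabov~\cite{Ka} and I.~Oppenheim~\cite{Op}. The splitting theorem is an analogue for the line of Y.~Shalom's theorem for Hilbert spaces~\cite{Sh}. Witte Morris has pointed out in lectures that the method of~\cite{DH} adapts to lattices in $p$-adic algebraic groups, so for those lattices we claim only a new proof. We know of no earlier general result on the line for exotic buildings or for non-arithmetic lattices in products of trees.
\end{remark}

\section{Ordering harmonic functions}\label{sec:chains}

In this section, we pass from an action on the line to a chain of harmonic functions. All actions on the line preserve orientation.

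A \emph{weighted $G$-graph} consists of a countable $G$-set $V$, with finite stabilizers and finitely many orbits, and a symmetric $G$-invariant function $w\colon V\times V\to[0,\infty)$ that vanishes on the diagonal. Vertices $x,y$ are \emph{neighbours} if $w(x,y)>0$, and each vertex is required to have finitely many neighbours. The graph need not be connected; when it is, $G$ is finitely generated. Put
\[
 \Delta f(x)=\sum_y w(x,y)\bigl(f(y)-f(x)\bigr).
\]
A function $f$ is \emph{harmonic} if $\Delta f=0$ and \emph{superharmonic} if $\Delta f\le0$. As $w$ takes finitely many values and the degrees are bounded, there is a constant $C$ such that
\begin{equation}\label{e:harnack}
 f(y)\le Cf(x)\quad\text{for all neighbours $x,y$ and all superharmonic $f\ge0$.}
\end{equation}

Let $Y$ be a $G$-set with finite stabilizers and finitely many orbits. For an invariant function $F$ on $Y$, we write $\gsum_{y}F(y)$ for the sum of $F(y)/|G_y|$ over a set of orbit representatives. If $\pi\colon Y\to Z$ is an equivariant map between two such sets, the orbit-stabilizer formula gives
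\begin{equation}\label{e:regroup}
 \gsum_{y\in Y}F(y)=\gsum_{z\in Z}\ \sum_{y\in\pi^{-1}(z)}F(y).
\end{equation}
Thus these sums can be regrouped like finite sums. Sums over $(x,y)$ range over ordered pairs of neighbours.

\begin{definition}
A \emph{chain} is a set $L$ of functions $V\to\RR$ that is invariant under the action $(gf)(x)=f(g^{-1}x)$, is totally ordered by pointwise comparison, and is mapped bijectively onto $\RR$ by $f\mapsto f(x)$, for every $x\in V$. It is \emph{harmonic} if all of its elements are harmonic.
\end{definition}

A chain is a copy of the line on which $G$ acts. Let $f_{x,c}$ denote its element with value $c$ at $x$, and put $\theta_{xy}(c)=f_{x,c}(y)$. Then $\theta_{xy}$ is an increasing homeomorphism with inverse $\theta_{yx}$, and it depends only on the orbit of $(x,y)$. Writing $a^+=\max(a,0)$, define
\[
 \Phi(c)=\gsum_{(x,y)}w(x,y)\int_{u<c}\bigl(\theta_{xy}(u)-c\bigr)^+du,
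 \qquad
 e(c)=\gsum_{(x,y)}w(x,y)\bigl((\theta_{xy}(c)-c)^+\bigr)^2 .
\]

\begin{lemma}\label{l:area}
Let $L$ be a chain.

{\rm(a)} For all $c$, we have $\Phi'(c)=\gsum_x\Delta f_{x,c}(x)$.

{\rm(b)} If $L$ is harmonic, then $\Phi$ is constant and $e(c)/2C\le\Phi\le Ce(c)$ for all $c$. In particular, there is a constant $D$ with $|f(x)-f(y)|\le D$ for all $f\in L$ and all neighbours $x,y$.
\end{lemma}

\begin{proof}
(a) The integral attached to $(x,y)$ has derivative $(\theta_{xy}(c)-c)^+-(c-\theta_{yx}(c))^+$. Interchanging $x$ and $y$ in the second term gives
\[
 \Phi'(c)=\gsum_{(x,y)}w(x,y)\bigl(\theta_{xy}(c)-c\bigr)=\gsum_x\Delta f_{x,c}(x).
\]

(b) By (a), $\Phi$ is constant. By~\eqref{e:harnack}, applied to differences of elements of $L$, both $\theta_{xy}$ and its inverse are $C$-Lipschitz when $x,y$ are neighbours. So the integral attached to $(x,y)$ lies between $d^2/2C$ and $Cd^2$, where $d=(\theta_{xy}(c)-c)^+$.
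\end{proof}

Suppose that $G$ acts on the line or on the circle. A \emph{family} is an assignment $x\mapsto\nu_x$ of a positive Radon measure to each vertex, such that $\nu_{gx}=g_*\nu_x$. We apply $\Delta$ to families by the same formula as to functions. Note that~\eqref{e:harnack} holds for superharmonic families.

\begin{theorem}\label{t:chain}
Let $(V,w)$ be a connected weighted $G$-graph, and let $G$ act on $\RR$ without a global fixed point.

{\rm(a)} There is a nonzero harmonic family $\nu$ that is \emph{extremal}: every harmonic family bounded above by a multiple of $\nu$ is a multiple of $\nu$.

{\rm(b)} For each nonzero harmonic family $\nu$ there is a harmonic chain $L$, with no $G$-fixed element, such that the following holds. Every difference of two elements of $L$ has the form $x\mapsto\int\psi\,d\nu_x$, with $\psi$ bounded and compactly supported, and every function $x\mapsto\nu_x((s,t])$ is such a difference.
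\end{theorem}

\begin{proof}
We first construct a superharmonic family. Let $S$ be a finite symmetric generating set of $G$, and $K$ a compact interval whose interior contains $0$ and the points $s(0)$, $s\in S$. Every orbit is unbounded in both directions, so it contains points $t\le0\le s(t)$ with $s\in S$. Then $0\le s(t)\le s(0)$. Hence the translates of the interior of $K$ cover $\RR$. Fix a vertex $o$ and a continuous, compactly supported function $\varphi\ge1_K$. For any constant $C'$, consider the families satisfying
\begin{equation}\label{e:base}
 \int\varphi\,d\nu_o=1,\qquad \nu_y\le C'\nu_x\ \text{ for all neighbours }x,y.
\end{equation}
They form a compact set in the topology of vague convergence at each vertex, since $\nu_x(gK)=\nu_{g^{-1}x}(K)$ is bounded in terms of the distance from $g^{-1}x$ to $o$.

Choose $\varepsilon>0$ such that the matrix $P=I+\varepsilon\Delta$ has nonnegative entries. For $1/2\le r<1$, the formula
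\[
 \nu^r_x=\sum_{n\ge0}r^n\sum_{g\in G}P^n(x,go)\,\delta_{g(0)}
\]
defines a family of finite measures with $rP\nu^r\le\nu^r$. After rescaling, these families satisfy~\eqref{e:base} with $C'$ independent of $r$. A limit point as $r\to1$ is a nonzero superharmonic family.

Now let $\nu$ be any nonzero superharmonic family. Finite subgroups act trivially on $\RR$. So we can choose functions $h_t\colon V\to\RR$, for $t\in\RR$, with
\[
 h_t(x)-h_s(x)=\nu_x((s,t])\quad(s<t),\qquad h_{gt}(gx)=h_t(x).
\]
Let $h_{t-}$ be the left limit at $t$, and let $L$ be the union of the straight segments from $h_{t-}$ to $h_t$. This set is invariant and totally ordered, and its differences are as described in~(b). Its nonnegative differences are superharmonic, so by~\eqref{e:harnack} evaluation at any vertex maps $L$ bijectively onto an interval. If $f\in L$ is not a least element, then $\inf\{t\mid h_t\ge f\}$ is a real number that depends equivariantly on $f$. Thus no such $f$ is fixed by $G$.

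Suppose that $\nu_o((-\infty,0])$ is finite. We may then take $h_t(x)=\nu_x((-\infty,t])$, so that every element of $L$ is superharmonic. Now $\theta_{xy}$ maps $(0,\nu_x(\RR))$ onto $(0,\nu_y(\RR))$. For $0<c<\min_x\nu_x(\RR)$, the definition of $\Phi(c)$, with $u>0$, and the proof of Lemma~\ref{l:area}(a) remain valid. We have $\Phi\ge0$, $\Phi(0+)=0$ and $\Phi'\le0$, whence $\Phi=0$. Therefore $\theta_{xy}(c)\le c$ and $\theta_{yx}(c)\le c$ for all neighbours $x,y$, which forces $\theta_{xy}(c)=c$. So the constant function $c$ lies in $L$. It is fixed by $G$, a contradiction. By symmetry, both half-lines have infinite measure, and $L$ is a chain with no fixed element.

Each function $c\mapsto\Delta f_{x,c}(x)$ is nonincreasing. By Lemma~\ref{l:area}(a), $\Phi$ is concave; being nonnegative on $\RR$, it is constant. Hence each of these nonincreasing functions is constant. This shows that $\nu$ is harmonic, and that $b=\Delta f$ does not depend on $f\in L$. The function $b$ is invariant and $\gsum_x b(x)=0$. On the finite-dimensional space of invariant functions, $\Delta$ is symmetric for the inner product given by $\gsum$, and its kernel consists of the constants. So $b=\Delta k$ for some invariant $k$, and the chain $L-k$ proves~(b).

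Finally, the harmonic families with $\int\varphi\,d\nu_o=1$ form a nonempty compact convex set, which contains a multiple of every nonzero harmonic family. An extreme point of this set proves~(a).
\end{proof}

\section{Comparing variances}\label{sec:variance}

In this section, we extract the same Euclidean data from actions on the line and on the circle.

Let $(V,w)$ be a weighted $G$-graph. For $z\in V$, let $U_z$ be the space of finite real combinations $\xi=\sum\xi(x)\delta_x$ of vertices in the component of $z$, with $\sum\xi(x)=0$.

\begin{definition}\label{d:variance}
A \emph{variance system} assigns to each vertex $z$ a positive semidefinite quadratic form $\|\cdot\|_z^2$ on $U_z$, subject to the following conditions.
\begin{enumerate}
\item[(i)] $\|g\xi\|_{gz}=\|\xi\|_z$ for all $g\in G$.
\item[(ii)] The forms at neighbouring vertices have the same null vectors.
\item[(iii)] The vector $\sum_y w(z,y)(\delta_y-\delta_z)$ is null for $\|\cdot\|_z$.
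\item[(iv)] If $\xi=\delta_x-\sum_zp_z\delta_z\in U_x$, where $p_z\ge0$ and $\sum p_z=1$, then
\[
 \|\xi\|_x^2\ \ge\ \sum_zp_z\|\xi\|_z^2 .
\]
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:variance}
Suppose that every variance system on $(V,w)$ is zero.

{\rm(a)} Every element of a harmonic chain is constant on each component of $V$.

{\rm(b)} If $V$ is connected, then every orientation-preserving action of $G$ on the circle preserves a probability measure.

{\rm(c)} If $V$ is connected and the hypothesis also holds for every subgroup of finite index in $G$, then $G$ is $1$-rigid.
\end{proposition}

\begin{proof}
(a) Let $L$ be a harmonic chain, and let $m_z$ be Lebesgue measure on $L$ in the coordinate $f\mapsto f(z)$. For $\xi\in U_z$, the function $F_\xi(f)=\sum\xi(x)f(x)$ is bounded on $L$, by Lemma~\ref{l:area}(b). Taking limits along a fixed nonprincipal ultrafilter on the positive integers, put
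\[
 \|\xi\|_z^2=\lim_R\frac1{2R}\int_{|f(z)|\le R}F_\xi^2\,dm_z .
\]
Conditions (i) and (iii) are immediate. For $x$ and $z$ in one component, the segments $\{|f(x)|\le R\}$ and $\{|f(z)|\le R\}$ differ by a set whose measure is bounded independently of $R$. So either segment may be used in the definition. Since $m_y\le Cm_z$ for neighbours $y,z$, condition (ii) follows. For $\xi$ as in (iv) and any compact segment $J$ of $L$,
\[
 \int_JF_\xi^2\,dm_x-\sum_zp_z\int_JF_\xi^2\,dm_z=\int_JF_\xi^2\,dF_\xi .
\]
The right side is the difference of two values of $F_\xi^3/3$, so it is bounded independently of $J$. Thus (iv) holds, with equality.

By hypothesis, all the forms vanish. Averaging the inequality $\Phi\le Ce(c)$ over $c$ gives
\[
 \Phi\le C\gsum_{(x,y)}w(x,y)\,\|\delta_y-\delta_x\|_x^2=0.
\]
Hence $e(c)=0$ for every $c$, and $f(y)\le f(x)$ for every $f\in L$ and every ordered pair of neighbours.

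(b) The families of probability measures on the circle form a compact convex set, which is nonempty because vertex stabilizers are finite. For small $\varepsilon>0$, the continuous affine map $I+\varepsilon\Delta$ preserves this set. It has a fixed point $\nu$, which is a harmonic family.

Suppose that $\nu$ has atoms, and let $a$ be the largest value of $\nu_x(\{t\})$. By the maximum principle, if $\nu_x(\{t\})=a$ for one $x$, then this holds for all $x$. The points $t$ with this property form a finite invariant set, and we are done.

Otherwise, for $\xi\in U_z$ the signed measure $\sum\xi(x)\nu_x$ has no atoms and has total mass zero. So it equals $dF_\xi$ for a continuous function $F_\xi$ of bounded variation on the circle, unique up to a constant. Put
\[
 \|\xi\|_z^2=\operatorname{Var}_{\nu_z}(F_\xi)=\min_{a\in\RR}\int(F_\xi-a)^2\,d\nu_z .
\]
Conditions (i), (ii) and (iii) follow from equivariance, \eqref{e:harnack} and harmonicity, respectively. For $\xi$ as in (iv), let $\mu=\sum p_z\nu_z$. Then $\nu_x-\mu=dF_\xi$, and
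\[
 \int_{S^1}F_\xi\,dF_\xi=\int_{S^1}F_\xi^2\,dF_\xi=0 .
\]
So $F_\xi$ has the same first two moments under $\nu_x$ and $\mu$. Variance is a concave function of the measure, and therefore
\[
 \operatorname{Var}_{\nu_x}(F_\xi)=\operatorname{Var}_{\mu}(F_\xi)\ge\sum_zp_z\operatorname{Var}_{\nu_z}(F_\xi).
\]
This is (iv).

By hypothesis, all the forms vanish. Thus each $F_\xi$ is constant on the common support of the $\nu_x$. It is continuous and locally constant off that support, so it is constant. Hence $\nu_x$ does not depend on $x$, and it is an invariant measure.

(c) A nontrivial action on the line restricts to an action without global fixed points on some open interval. Theorem~\ref{t:chain} then gives a harmonic chain with no fixed element, contrary to~(a). So $G$ and its subgroups of finite index act only trivially on the line. In particular, their abelianizations are finite.

Let $G$ act on the circle. After passing to a subgroup of index at most $2$, the action preserves orientation and, by (b), a probability measure. The rotation number is then a homomorphism to $\RR/\ZZ$ whose kernel fixes every point of the support of that measure. This kernel has finite index. It acts on the complement of a fixed point, which is a line, and so it acts trivially.
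\end{proof}

\section{Spectral gaps and buildings}\label{sec:buildings}

In this section, we show that spectral gaps in links force all variance systems to vanish.

Let $X$ be a locally finite simplicial $2$-complex in which every vertex and edge lies in a triangle. Give each triangle $\sigma$ a weight $a(\sigma)>0$; the usual choice is $a=1$. Let $w(x,y)$ be the total weight of the triangles containing the edge $xy$. The \emph{spectral gap} $\lambda(z)$ of a connected link is the least positive eigenvalue of its normalized weighted Laplacian. Thus
\begin{equation}\label{e:gap}
 \sum_{\sigma=\{z,x,y\}}a(\sigma)\|f_x-f_y\|^2\ \ge\ \lambda(z)\sum_{\sigma=\{z,x,y\}}a(\sigma)\bigl(\|f_x\|^2+\|f_y\|^2\bigr)
\end{equation}
whenever the $f_x$ are vectors in a Euclidean space with $\sum_xw(z,x)f_x=0$. Both sums run over the triangles containing $z$.

\begin{theorem}\label{t:spectral}
Let $G$ act geometrically on a connected weighted $2$-complex $X$ as above, preserving the weights. If every link is connected and $\lambda(z)>1/2$ for every vertex $z$, then $G$ is $1$-rigid.
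\end{theorem}

\begin{proof}
The hypotheses pass to subgroups of finite index. By Proposition~\ref{p:variance}(c), it is enough to show that every variance system is zero.

For a triangle $\sigma=\{x,y,z\}$, put $q(\sigma,x)=2\delta_x-\delta_y-\delta_z$, and define
\[
 T=\gsum_z\ \sum_{\sigma=\{z,x,y\}}a(\sigma)\Bigl(\|q(\sigma,x)\|_z^2+\|q(\sigma,y)\|_z^2-2\|q(\sigma,z)\|_z^2\Bigr).
\]
Using~\eqref{e:regroup}, collect the terms that involve a given $q(\sigma,x)$. They add up to
\[
 a(\sigma)\Bigl(\|q(\sigma,x)\|_y^2+\|q(\sigma,x)\|_z^2-2\|q(\sigma,x)\|_x^2\Bigr),
\]
which is nonpositive by (iv). So $T\le0$.

On the other hand, fix $z$ and put $f_x=\delta_x-\delta_z$. The term of $\sigma=\{z,x,y\}$ in the inner sum is $a(\sigma)$ times
\[
 \|2f_x-f_y\|_z^2+\|2f_y-f_x\|_z^2-2\|f_x+f_y\|_z^2=6\|f_x-f_y\|_z^2-3\bigl(\|f_x\|_z^2+\|f_y\|_z^2\bigr).
\]
By (iii), we may apply~\eqref{e:gap} in the quotient of $U_z$ by its null vectors. Hence the inner sum is at least $(6\lambda(z)-3)\sum_xw(z,x)\|f_x\|_z^2$. Since $T\le0$, every $f_x$ is null at $z$. By (ii) and connectedness, all the forms vanish.
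\end{proof}

Some two-dimensional affine buildings have links with gap at most $1/2$. To treat all buildings, we adapt the vectors $q(\sigma,x)$ to the shape of a Euclidean chamber. Buildings are regarded as simplicial complexes and are assumed to be locally finite.

\begin{theorem}\label{t:building}
Let $G$ act geometrically on a thick irreducible affine building of dimension at least $2$. Then $G$ is $1$-rigid.
\end{theorem}

The role of~\eqref{e:gap} will be played by an inequality of Kassabov~\cite{Ka}, for which we include a short proof. The \emph{cosine} of two subspaces $H,H'$ of a Euclidean space is the least $\epsilon\ge0$ such that $|\langle u,u'\rangle|\le\epsilon\|u\|\|u'\|$ for all $u\in H$ and $u'\in H'$ orthogonal to $H\cap H'$.

\begin{lemma}[Kassabov]\label{l:angles}
Let $H_1,\dots,H_n$ be subspaces of a finite-dimensional Euclidean space. Let $E$ be the symmetric matrix with zero diagonal in which $E_{jk}$ is the cosine of $H_j$ and $H_k$, and suppose that $E$ has spectral radius less than $1$. If $f$ is orthogonal to $\bigcap H_j$ and $d_j=\operatorname{dist}(f,H_j)$, then
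\[
 \|f\|^2\le d^{\mathsf T}(I-E)^{-1}d .
\]
\end{lemma}

\begin{proof}
Let $P_j$ be the orthogonal projection onto $H_j^\perp$. For $j\ne k$, split the space into mutually orthogonal lines and planes invariant under $P_j$ and $P_k$. This gives $\langle P_ju,P_ku\rangle\ge-E_{jk}\|P_ju\|\|P_ku\|$ for all $u$.

Put $f_t=\exp(-t\sum P_j)f$ and $d_j(t)=\|P_jf_t\|$. Then $(d_j^2)'=-2\sum_k\langle P_jf_t,P_kf_t\rangle$, so $d'\le-(I-E)d$ coordinatewise for almost every $t$. The matrix $M=(I-E)^{-1}=\sum_{i\ge0}E^i$ has nonnegative entries, whence
\[
 (d^{\mathsf T}Md)'\le-2\,d^{\mathsf T}d=(\|f_t\|^2)'.
\]
So the locally Lipschitz function $d^{\mathsf T}Md-\|f_t\|^2$ is nonincreasing. It tends to $0$ as $t\to\infty$, and hence it is nonnegative at $t=0$.
\end{proof}

Let $X$ be a building as in Theorem~\ref{t:building}. For distinct vertices $x,y$ of a chamber $\sigma$, the link of $\sigma\setminus\{x,y\}$ is a finite thick generalized $m_{xy}$-gon, with $m_{xy}\in\{2,3,4,6\}$. Put $A_{xx}=1$ and $A_{xy}=-\cos(\pi/m_{xy})$. This is the cosine matrix of an irreducible affine Coxeter diagram. Its proper principal submatrices are positive definite, and its kernel is spanned by a unique positive vector $(\kappa_x)_{x\in\sigma}$ with sum $1$. The numbers $A_{xy}$ and $\kappa_x$ depend only on the types of the vertices, and every automorphism of $X$ preserves them. Define
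\begin{equation}\label{e:weights}
 w(x,y)=-\sum_{\sigma\ni x,y}\kappa_xA_{xy}\kappa_y\quad(x\ne y),
 \qquad
 q(\sigma,x)=\sum_{y\in\sigma}A_{xy}\kappa_y\delta_y .
\end{equation}
The resulting weighted graph is connected, since the Coxeter diagram is connected. For fixed $\sigma$, the vectors $q(\sigma,x)$ span the space of combinations of vertices of $\sigma$ with sum zero.

We also use the eigenvalues of generalized polygons, due to W.~Feit and G.~Higman~\cite{FH}. The incidence graph of a finite generalized $m$-gon with valencies $s+1,t+1\ge3$ has second largest adjacency eigenvalue $\rho$, where
\[
 \rho^2=0,\quad s,\quad s+t,\quad s+t+\sqrt{st}\qquad\text{for }m=2,\ 3,\ 4,\ 6,
\]
respectively, and $s=t$ when $m=3$. Since $(s-1)(t-1)>0$, it follows that
\begin{equation}\label{e:polygon}
 \frac{\rho}{\sqrt{(s+1)(t+1)}}\le\cos\frac\pi m,\quad\text{with strict inequality when }m\ge3.
\end{equation}

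The next statement allows several components, for use in Section~\ref{sec:products}.

\begin{proposition}\label{p:building}
Let $G$ act geometrically on a disjoint union of copies of $X$. Then every variance system for the weights~\eqref{e:weights} is zero.
\end{proposition}

\begin{proof}
For a vertex $z$, put
\[
 Q(z)=\sum_{\sigma\ni z}\ \sum_{x\in\sigma}\kappa_zA_{zx}\kappa_x\,\|q(\sigma,x)\|_z^2 .
\]
The vector $q(\sigma,x)/\kappa_x$ has the form required in (iv), so $\sum_{z\in\sigma}A_{xz}\kappa_z\|q(\sigma,x)\|_z^2\ge0$. Regrouping by the pairs $(\sigma,x)$, we obtain
\begin{equation}\label{e:total}
 \gsum_zQ(z)\ge0 .
\end{equation}

Fix $z$, and let $J$ be the set of types other than that of $z$. Let $\mathcal E$ be the Euclidean space obtained from the elements of $U_z$ supported on the star of $z$ by dividing out the null vectors. We work with functions from the set of chambers containing $z$ to $\mathcal E$, with the $\ell^2$ norm. For $j\in J$, let $\sigma_j$ be the vertex of type $j$ of a chamber $\sigma$, and let $H_j$ be the space of functions that depend only on $\sigma\setminus\{\sigma_j\}$. The link of $z$ is gallery connected, so $\bigcap H_j$ consists of the constant functions.

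The pair $H_j,H_k$ splits orthogonally over the residues of type $\{j,k\}$. On each residue its cosine is at most the left side of~\eqref{e:polygon}. Hence the matrix $E$ of Lemma~\ref{l:angles} satisfies
\[
 I-E=A_J+B,
\]
where $A_J$ is the principal submatrix of $A$ on $J$, the entries of $B$ are nonnegative, and $B_{jk}>0$ whenever $j$ and $k$ are joined in the Coxeter diagram. As $A_J$ is positive definite and $0\le E\le I-A_J$ entrywise, the Perron--Frobenius theorem shows that $E$ has spectral radius less than $1$. Put $M=(I-E)^{-1}$, so that $M\ge I$ entrywise.

Let $f(\sigma)=q(\sigma,z)$, $f_j(\sigma)=q(\sigma,\sigma_j)$ and $\beta_j=-A_{zj}\ge0$. We have
\[
 \kappa_z\sum_{\sigma\ni z}f(\sigma)=\sum_yw(z,y)(\delta_z-\delta_y),
\]
so $f$ is orthogonal to the constants, by (iii). The vertex $\sigma_j$ has coefficient zero in $f(\sigma)+\beta_jf_j(\sigma)$. Thus $f+\beta_jf_j\in H_j$, and $\operatorname{dist}(f,H_j)\le\beta_j\|f_j\|$. Lemma~\ref{l:angles} now gives
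\begin{equation}\label{e:local}
 \|f\|^2\le\sum_{j,k}M_{jk}\beta_j\beta_k\|f_j\|\|f_k\|\le\sum_j(M\beta)_j\,\beta_j\|f_j\|^2 .
\end{equation}
Put $v_j=\kappa_j/\kappa_z$. The relation $A\kappa=0$ gives $A_Jv=\beta$. Hence $v-M\beta=MBv\ge Bv$ coordinatewise, and
\[
 \frac{Q(z)}{\kappa_z^2}=\|f\|^2-\sum_jv_j\beta_j\|f_j\|^2\le-\sum_j(Bv)_j\,\beta_j\|f_j\|^2\le0 .
\]
Comparing with~\eqref{e:total}, we see that $(Bv)_j\beta_j\|f_j\|^2=0$ for every $z$ and $j$.

Suppose that the type $j$ has at least two neighbours in the Coxeter diagram. If the type of $z$ is one of them, then $\beta_j>0$ and $(Bv)_j>0$, so $f_j=0$. By (ii), $q(\sigma,\sigma_j)$ is null at every vertex of its component, for every chamber $\sigma$. Now suppose that the type of $z$ has just one neighbour $j$. The diagram is connected and has at least three nodes, so $j$ has at least two neighbours. Then~\eqref{e:local} shows that $q(\sigma,z)$ is null as well. Thus all the vectors $q(\sigma,x)$ are null, and those in the component of $z$ span $U_z$.
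\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:building}]
Apply Proposition~\ref{p:building} to $G$ and to its subgroups of finite index, and then use Proposition~\ref{p:variance}(c).
\end{proof}

\section{Ordering lattices in products}\label{sec:products}

In this section there is no spectral gap. We use instead the fact that the Laplacians of the factors of a product commute.

Let $G$ act on connected locally finite graphs $X_1,\dots,X_n$, and suppose that the diagonal action on their product is geometric. Let $N_i$ be the normal subgroup of $G$ generated by the stabilizers of the vertices of $X_i$.

\begin{theorem}\label{t:split}
If $G$ has a nontrivial left-orderable quotient, then so does $G/N_i$, for some $i$.
\end{theorem}

Give the edges of each $X_i$ positive $G$-invariant weights. The vertex set $V$ of the product is then a connected weighted $G$-graph. Its Laplacian is a sum $\Delta=\Delta_1+\dots+\Delta_n$ of commuting operators, where $\Delta_i$ acts on the $i$th coordinate. Assume that $G$ acts on $\RR$ without a global fixed point. By Theorem~\ref{t:chain}, we may fix an extremal harmonic family $\nu$ and a corresponding harmonic chain $L$. Let $D$ be as in Lemma~\ref{l:area}(b).

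\begin{lemma}\label{l:separate}
For all $i$ and all $f\in L$, we have $\Delta_i\nu=0$ and $\Delta_if=0$.
\end{lemma}

\begin{proof}
For small $\varepsilon>0$, the measures $(I+\varepsilon\Delta_i)\nu$ form a harmonic family. By~\eqref{e:harnack}, it is bounded by a multiple of $\nu$. So $\Delta_i\nu=a\nu$ for some real $a$, and $\Delta_i(f-f')=a(f-f')$ for all $f,f'\in L$. At a given vertex, the left side is bounded while $f-f'$ takes every real value. Hence $a=0$.

It follows that $b=\Delta_if$ does not depend on $f\in L$. This function is invariant and harmonic, so it is constant. Apply Lemma~\ref{l:area}(a) to the weighted graph on $V$ whose Laplacian is $\Delta_i$. The corresponding function $\Phi$ is nonnegative on $\RR$ and has constant derivative $\gsum_xb$. Therefore $b=0$.
\end{proof}

\begin{lemma}\label{l:sum}
Every $f\in L$ has the form $f(x_1,\dots,x_n)=f_1(x_1)+\dots+f_n(x_n)$.
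\end{lemma}

\begin{proof}
Write vertices as $(x_1,x')$ and put $\Delta'=\Delta-\Delta_1$. Let $Y$ be the set of triples $\eta=(x_1,y_1,x')$ in which $x_1,y_1$ are neighbours in $X_1$. It is a weighted $G$-graph with Laplacian $\Delta'$. For $f\in L$, put
\[
 h(\eta,f)=f(x_1,x'),\qquad u(\eta,f)=f(y_1,x')-f(x_1,x').
\]
Both are $\Delta'$-harmonic in $\eta$, and $|u|\le D$. By symmetry among the factors, it suffices to show that $u$ does not depend on $x'$.

Let $m_\eta$ be Lebesgue measure on $L$ in the coordinate $h(\eta,\cdot)$. Then $\Delta'm=0$. Let $F(\eta,f)$ be invariant, continuous in $f$, and zero when $|h|$ is large. The symmetry of the weights gives
\begin{equation}\label{e:green}
 \gsum_\eta\int\Delta'F\,dm_\eta=\gsum_\eta\int F\,d(\Delta'm)_\eta=0 .
\end{equation}
For $a\in\RR$, $R>D$ and $\varepsilon>0$, take
\[
 F=(u-a-\varepsilon k)^+,\qquad\text{where }k=(|h|-R)^+ .
\]
The function $\Delta'k$ is bounded, and vanishes unless $R-D<|h|<R+D$. Convexity of the positive part gives $\Delta'F\ge-\varepsilon|\Delta'k|$. Where $|h|\le R-D$, we have $\Delta'F=\Delta'(u-a)^+\ge0$. So~\eqref{e:green} yields
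\[
 0\le\gsum_\eta\int_{|h|\le R-D}\Delta'(u-a)^+\,dm_\eta\le\varepsilon\gsum_\eta\int|\Delta'k|\,dm_\eta ,
\]
and the last sum is finite. Let $\varepsilon\to0$ and then $R\to\infty$. By continuity, $\Delta'(u-a)^+$ vanishes everywhere, for every $a$. Taking $a=u(\eta,f)$, we find that $u(\eta',f)\le u(\eta,f)$ for every neighbour $\eta'$ of $\eta$. Exchanging $\eta$ and $\eta'$ gives equality.
\end{proof}

\begin{proposition}\label{p:factor}
There is an index $i$ such that some element of $L$ depends on $x_i$ and $G/N_i$ acts nontrivially on the line.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:sum} and Theorem~\ref{t:chain}(b), the difference $\nu_{(x_1,x')}-\nu_{(y_1,x')}$ does not depend on $x'$. The measures $\nu_x$ are mutually absolutely continuous. Taking infima of densities, define a family $\mu\le\nu$ by
\[
 \mu_{(x_1,x')}=\inf_{y'}\nu_{(x_1,y')}.
\]
Then $\mu$ depends only on $x_1$, and $\nu-\mu$ does not depend on $x_1$. By Lemma~\ref{l:separate}, $\mu$ is harmonic, so it is a multiple of $\nu$. Thus $\nu$ either depends only on $x_1$ or does not depend on $x_1$. The same holds for every coordinate. After renumbering, we may assume that $\nu$ depends only on $x_1$. Then so does every difference of elements of $L$.

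Suppose that some $f=f_1+\dots+f_n\in L$ has a nonconstant summand $f_j$ with $j\ge2$. For $g\in G$, the function $gf-f$ depends only on $x_1$, so $gf_j-f_j$ is a constant $\chi(g)$. The map $\chi\colon G\to\RR$ is a homomorphism that vanishes on $N_j$. It is nonzero, since an invariant harmonic function on $X_j$ is constant. So $G/N_j$ acts nontrivially by translations, and we take $i=j$.

Otherwise, every $f\in L$ is a function of $x_1$ alone. It is nonconstant, because $L$ has no fixed element. If $g$ fixes a vertex of $X_1$, then $gf$ and $f$ agree at that vertex, and hence $gf=f$. So $G/N_1$ acts on the line $L$ without a global fixed point, and we take $i=1$.
\end{proof}

Theorem~\ref{t:split} follows, since a nontrivial countable left-orderable group acts on the line without a global fixed point. We can now prove~($\ddag$).

\begin{theorem}\label{t:trees}
Let $G$ act on $X_1,\dots,X_n$, each of which is a locally finite tree or a thick irreducible affine building of dimension at least $2$. Suppose that the diagonal action on the product is geometric. The following are equivalent.
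\begin{enumerate}
\item[(a)] $G$ has a nontrivial left-orderable quotient.
\item[(b)] $G$ maps onto $\ZZ$.
\item[(c)] Some $X_i$ is a tree whose barycentric subdivision has a quotient by $G$ containing a cycle.
\end{enumerate}
\end{theorem}

\begin{proof}
By Bass--Serre theory, the fundamental group of the quotient graph in (c) is the quotient of $G$ by the subgroup generated by the elements that fix a vertex or invert an edge of $X_i$. So (c) implies (b), and clearly (b) implies (a).

Assume (a). Give the edges of the trees weight $1$, and give the other factors the weights~\eqref{e:weights}, discarding edges of weight zero. Let $L$ and $i$ be as in Proposition~\ref{p:factor}. By Lemma~\ref{l:separate}, $L$ is a harmonic chain for $\Delta_i$, whose graph is a disjoint union of copies of $X_i$. If $X_i$ were not a tree, Propositions~\ref{p:building} and~\ref{p:variance}(a) would show that no element of $L$ depends on $x_i$. Hence $X_i$ is a tree.

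The square of an element inverting an edge of $X_i$ lies in $N_i$, and $\Homeo_+(\RR)$ is torsion-free. So the nontrivial action of $G/N_i$ on the line factors through the fundamental group of the quotient graph. This proves (c).
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{A test on a generating set}

Let $S$ be a finite symmetric generating set of an infinite group $G$, with $1\notin S$. Following \.Zuk~\cite{Zu03}, form the graph on $S$ in which $s$ and $t$ are joined when $s^{-1}t\in S$. This is the link of each vertex in the complex with vertex set $G$ and triangles $\{g,gs,gt\}$, for $s$ and $t$ joined. If the graph is connected and has spectral gap greater than $1/2$, then $G$ and all of its subgroups of finite index are $1$-rigid, by Theorem~\ref{t:spectral}. Thus one eigenvalue computation excludes left orders on every nontrivial quotient of every subgroup of finite index. In particular, no group passing this test can serve as an example for~\cite[Questions 2 and 3]{Na18}. We make no claim about groups known only to have property~(T).

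For $G=\ZZ^2$ and $S=\{\pm(1,0),\pm(0,1),\pm(1,1)\}$, the graph is a hexagon, whose gap is exactly $1/2$. So the strict inequality is needed.

\subsection{Lattices on affine buildings}

Theorem~\ref{t:building} applies to every cocompact lattice on a thick building of type $\widetilde A_2$, $\widetilde C_2$ or $\widetilde G_2$, including buildings whose automorphism group is discrete. For an individual lattice, one may find a finite obstruction to orderability by computer; for instance, an $\widetilde A_2$ lattice studied by G.~Gardam does not even have unique products~\cite{MS}. Such an obstruction need not pass to subgroups of finite index, whereas the hypothesis of Theorem~\ref{t:building} does. Through Bruhat--Tits buildings, the theorem also covers cocompact lattices in simple algebraic groups of rank at least $2$ over non-archimedean local fields of any characteristic.

\subsection{Amalgams of free groups}

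The Burger--Mozes groups~\cite{BM} are infinite simple groups that act freely and cocompactly on a product of two trees. They do not map onto $\ZZ$, so by Theorem~\ref{t:trees} none of them is left-orderable. The same holds for every infinite cocompact lattice in a product of trees that preserves the factors and has finite abelianization.

Consider the action of a Burger--Mozes group on one of its two trees. The vertex stabilizers are finitely generated free groups, and the construction of~\cite{DS} gives each of them explicit left orders. The edge stabilizers have finite index in the vertex stabilizers. By the criterion of~\cite{BG,Ch}, our result says that there is no way to choose nonempty, conjugation-invariant sets of left orders on these free groups that are compatible along the edges.

\begin{thebibliography}{99}

\bibitem{BFS} U. Bader, A. Furman and A. Shaker, \emph{Superrigidity, Weyl groups, and actions on the circle}, preprint, 2006.

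\bibitem{BS} W. Ballmann and J. \'Swi\c{a}tkowski, \emph{On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes}, Geom. Funct. Anal. \textbf{7} (1997), 615--645.

\bibitem{BG} V. V. Bludov and A. M. W. Glass, \emph{Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup}, Proc. Lond. Math. Soc. (3) \textbf{99} (2009), 585--608.

\bibitem{BMo} M. Burger and N. Monod, \emph{Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. \textbf{1} (1999), 199--235.

\bibitem{BM} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{92} (2000), 151--194.

\bibitem{Ch} I. M. Chiswell, \emph{Right orderability and graphs of groups}, J. Group Theory \textbf{14} (2011), 589--601.

\bibitem{DH} B. Deroin and S. Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

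\bibitem{DKNP} B. Deroin, V. Kleptsyn, A. Navas and K. Parwani, \emph{Symmetric random walks on $\Homeo^+(\RR)$}, Ann. Probab. \textbf{41} (2013), 2066--2089.

\bibitem{DNR} B. Deroin, A. Navas and C. Rivas, \emph{Groups, orders, and dynamics}, arXiv:1408.5805.

\bibitem{DS} W. Dicks and Z. \v{S}uni\'c, \emph{Orders on trees and free products of left-ordered groups}, arXiv preprint, 2014.

\bibitem{DJ} J. Dymara and T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.

\bibitem{FH} W. Feit and G. Higman, \emph{The nonexistence of certain generalized polygons}, J. Algebra \textbf{1} (1964), 114--131.

\bibitem{Ga} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. (2) \textbf{97} (1973), 375--423.

\bibitem{Gh} \'E. Ghys, \emph{Actions de r\'eseaux sur le cercle}, Invent. Math. \textbf{137} (1999), 199--231.

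\bibitem{Ka} M. Kassabov, \emph{Subspace arrangements and property T}, Groups Geom. Dyn. \textbf{5} (2011), 445--477.

\bibitem{MS} I. Mian and S. Siddique, \emph{A machine-checked proof that Gardam's $\widetilde A_2$ lattice does not have unique products}, arXiv:2609.22380.

\bibitem{Na02} A. Navas, \emph{Actions de groupes de Kazhdan sur le cercle}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002), 749--758.

\bibitem{Na18} A. Navas, \emph{Group actions on 1-manifolds: a list of very concrete open questions}, arXiv:1712.06462.

\bibitem{Op} I. Oppenheim, \emph{Property (T) for groups acting on affine buildings}, preprint, 2024.

\bibitem{Pa} P. Pansu, \emph{Formules de Matsushima, de Garland et propri\'et\'e (T) pour des groupes agissant sur des espaces sym\'etriques ou des immeubles}, Bull. Soc. Math. France \textbf{126} (1998), 107--139.

\bibitem{Sh} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

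\bibitem{Th} W. P. Thurston, \emph{Three-manifolds, foliations and circles, II}, unfinished manuscript, 1998.

\bibitem{Wi} D. Witte, \emph{Arithmetic groups of higher $\QQ$-rank cannot act on $1$-manifolds}, Proc. Amer. Math. Soc. \textbf{122} (1994), 333--340.

\bibitem{WZ} D. Witte and R. J. Zimmer, \emph{Actions of semisimple Lie groups on circle bundles}, Geom. Dedicata \textbf{87} (2001), 91--121.

\bibitem{Zu96} A. \.Zuk, \emph{La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{323} (1996), 453--458.

\bibitem{Zu03} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. \textbf{13} (2003), 643--670.

\end{thebibliography}

\end{document}
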